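\documentclass[11pt]{article}
\usepackage{amssymb,latexsym,amsmath,amsthm}
\def\R{\mathbb R}
\def\supp{\mathrm{supp}\,}
\def\dr{\partial_r}
\def\ds{\partial_s}
\def\vv{\langle v\rangle}
\newcommand{\prf}{\noindent{\bf Proof.\ }}
\newcommand{\prfe}{\hspace*{\fill} $\Box$\par\smallskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{Collapse of cold matter and the\\ Einstein-Vlasov system}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A spherically symmetric collisionless gas is gravitationally bound if its
ADM mass $M$ is less than its rest mass $N$. We prove that such a gas
develops a black hole or a naked singularity whenever the angular momenta
of its particles are exponentially small in $(1-M/N)^{-3/2}$, and that the
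exponent $3/2$ is optimal. The gas may be arbitrarily dilute and
inhomogeneous. In particular, for spherical dust data which are bound or
somewhere ingoing, every sufficiently cold Vlasov approximation launches a
geodesically incomplete spacetime.
\end{abstract}

\section{Introduction}

A ball of dust which is released from rest collapses, whatever its density
profile. In general relativity the outcome is a black hole if the ball is
homogeneous \cite{OS}, and it can be a naked singularity if it is not
\cite{Chr}. Suppose now that the particles are given small random
velocities, so that the dust becomes a collisionless gas. In Newtonian
gravity any amount of velocity dispersion removes the singularity
\cite{LP,Pf}, although Rein and Taegert \cite{RT} showed that the gas can
follow the homogeneous collapse for as long as one likes. Rendall \cite{Ren}
suggested that dispersion may also dissolve the naked singularities of
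relativistic dust. We show that in general relativity a sufficiently cold,
bound gas always becomes singular, and we determine the optimal order of the
smallness which guarantees this.

We use units in which the speed of light, the gravitational constant, and
the rest mass of a particle equal $1$, and we write $\vv=\sqrt{1+|v|^2}$.
In the Einstein-Vlasov system the particles move on timelike geodesics, and
their density $f\geq 0$ on phase space provides the energy momentum tensor
in the Einstein equations. A non-trivial, non-negative function
$\mathring f\in C_c^\infty(\R^6)$ is called {\em admissible} if
$\mathring f(Ax,Av)=\mathring f(x,v)$ for $A\in\mathrm{SO}(3)$ and
\[
\mathring m(r):=\int_{|x|\leq r}\int \vv \mathring f\,dv\,dx<\frac r2,
\quad r>0.
\]
Such a function determines asymptotically flat data on $\Sigma=\R^3$ as in
\cite{RR}: the metric of $\Sigma$ is $e^{2\lambda}dr^2+r^2d\omega^2$, where
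$d\omega^2$ is the round metric and $e^{-2\lambda}=1-2\mathring m/r$, the
normal derivative of the area radius $r$ vanishes, and $v$ is the momentum
in an orthonormal frame. These data have a unique maximal globally
hyperbolic development, which is smooth and spherically symmetric,
cf.~\cite{CB,DR}. Its Hawking mass $m$ is defined by
$1-2m/r=g(\nabla r,\nabla r)$. In the future of $\Sigma$ a sphere of
symmetry is trapped if $2m>r$ and marginally trapped if $2m=r$.

The ADM mass $M$, the rest mass $N$, and the root mean square angular
momentum $\ell$, given by
\[
M=\iint \vv\mathring f\,dv\,dx,\quad
N=\iint e^{\lambda}\mathring f\,dv\,dx,\quad
\ell^2=\frac1N\iint |x\times v|^2 e^{\lambda}\mathring f\,dv\,dx,
\]
are conserved quantities. Let $R$ be any radius such that $\mathring f=0$
for $|x|\geq R$. We define the fractional binding energy and the size of
the data by
\[
\kappa:=1-\frac MN,\qquad D:=R\,\max e^{2\lambda}>2M .
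\]

\begin{theorem}\label{thm:main}
Let $\mathring f$ be admissible with $\kappa>0$ and
\begin{equation}\label{cold}
\ln\frac M\ell\geq 10^5K,\quad\mbox{where}\quad
K:=\kappa^{-3/2}+\ln\frac DM .
\end{equation}
Then its development is future null geodesically incomplete. More
precisely, let
\begin{equation}\label{r1S}
r_1:=\frac{(N-M)^2}{160\,D},\qquad S:=2\cdot 10^4KD,
\end{equation}
and let $\gamma$ be the ingoing radial light ray which leaves $\Sigma$ at
the radius $r$ where $\int_0^re^{2\lambda}=S$. Then one of the following
holds.
\begin{itemize}
\item[(a)]
$\gamma$ meets a marginally trapped sphere of radius at least $r_1$. The
spacetime then contains a black hole and has a complete future null
infinity.
\item[(b)]
$\gamma$ has finite affine length, and $r>r_1$ and $2m<r$ all along
$\gamma$.
\end{itemize}
\end{theorem}

Apart from the logarithm of the initial size, the criterion involves only
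conserved quantities. Nothing is assumed about the shape of $\mathring f$,
its derivatives, or the direction of motion, and $2\mathring m/r$ may be as
small as we please. The radius $r_1$ and the time $S$ do not depend on
$\ell$, so the black hole in (a) does not shrink away as the gas gets colder.

First singularities in the untrapped region emanate from the center
\cite{DR}, so (b) describes a light ray which runs into the Cauchy horizon
of a central, at least locally naked singularity. We do not exclude (b);
to do so for generic data is a case of the cosmic censorship problem, which
the present paper does not settle. What the theorem excludes is that the
gas disperses, oscillates, or settles down to a regular state.

The exponential smallness in \eqref{cold} is not a defect of the proof.

\begin{theorem}\label{thm:sharp}
There exist $c>0$ and a family of static, causally geodesically complete
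solutions with admissible data along which $0<\kappa\to0$ and
\[
\ln\frac M\ell\geq c\,\kappa^{-3/2},\qquad \frac DM\leq\frac1{c\,\kappa}.
\]
Hence Theorem~\ref{thm:main} fails if $3/2$ is replaced by a smaller
exponent, whatever constant replaces $10^5$.
\end{theorem}

If some of the particles already move inward, then the gas need not be
bound, and only these particles need to be cold.

\begin{theorem}\label{thm:in}
Let $\mathring f$ be admissible, $w_0,\ell_0>0$, and let
$Z\subset\supp\mathring f\cap\{x\neq0\}$ be a compact, spherically
symmetric set on which $e^{-\lambda}x\cdot v/|x|\leq-w_0$ and
$|x\times v|\leq\ell_0$. Assume that
\[
P:=\iint_Z\frac{|x\cdot v|}{|x|}\mathring f\,dv\,dx>0
\quad\mbox{and}\quad
\ln\frac{w_0P}{2\ell_0}>\left(2+\frac1{w_0^2}\right)\frac DP .
\]
Then the development is future causally geodesically incomplete.
\end{theorem}

We state two consequences. Spherically symmetric dust data consist of a
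radial function $0\leq n\in C_c^\infty(\R^3)$, $n\not\equiv0$, and a smooth
radial vector field $u$. They correspond to $n(x)\,\delta(v-u(x))$ in place
of $\mathring f$, and we again require $2\mathring m<r$.

\begin{corollary}\label{cor:dust}
Assume that the dust data satisfy $M<N$, as they do if $u=0$, or that
$x\cdot u(x)<0$ at some point where $n(x)>0$. Then there exists
$\epsilon>0$ such that every admissible $\mathring f$ with
$\int\mathring f\,dv=n$ which vanishes for $|v-u(x)|>\epsilon$ has a future
causally geodesically incomplete development.
\end{corollary}

This covers the time symmetric data for which Christodoulou \cite{Chr}
found naked singularities. The second consequence concerns data near
Minkowski space.

\begin{corollary}\label{cor:small}
Let $k\in\mathbb N$, $a<4$, and $\eta>0$. There is an admissible
$\mathring f$, supported in $1<|x|<2$, with a future causally geodesically
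incomplete development, such that $\vv^a\mathring f$, the initial energy
momentum tensor, the second fundamental form of $\Sigma$, and the deviation
of its metric from the Euclidean one all have $C^k$ norm at most $\eta$.
\end{corollary}

Thus the stability theorems for Minkowski space \cite{FJS,LT,RR} cannot do
without a stronger control of the large momenta.

As far as we know, all previous collapse results for this system concern
specially prepared data. Rendall \cite{Ren} obtained trapped surfaces by a
continuity argument. The data in \cite{A12,AKR,AR10} contain a shell which
is aimed at its own Schwarzschild radius, and those in \cite{King} are at
rest, but close to being trapped. The work closest to ours is
\cite{AR25}, where Andr\'easson and Rein carry out the program proposed in
\cite{RT}. They prove that suitable approximations of the homogeneous
Oppenheimer-Snyder data form a trapped surface, so that for those data no
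alternative like (b) is needed, and they raise the problem of perturbing
dust solutions with naked singularities. Dust-like data are studied
numerically in \cite{Mar}, and a result of Feh\'ert\'oi-Nagy on the
convergence of Vlasov to dust solutions on compact sets is announced in
\cite{Sm}. In form, Theorem~\ref{thm:main} resembles the blow-up theorem of
Glassey and Schaeffer \cite{GS} for negative energy solutions of the
relativistic Vlasov-Poisson system. Here binding alone does not suffice,
because there are bound steady states. Virial inequalities for steady
states are derived in \cite{CCSS}.

Our proof does not compare the gas with dust. It rests on the following
mechanism. Particles on nearly radial orbits which pass through the center
at a rate $\Phi$ build up a density of order $r^{-2}$ and hence a
logarithmically deep potential. This is familiar in stellar dynamics, and
it is remarked in \cite{AE}, without proof, that a cusp with divergent
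potential should collapse in a relativistic theory. In general relativity
there is a metric coefficient $b\in]0,1]$ which on average loses an amount
of order $\Phi$ over each dyadic range of radii, so that
$\Phi\ln(M/\ell)$ must stay bounded. But a bound gas keeps returning to the
center at a rate $\Phi\gtrsim\kappa^{3/2}$. We make this precise by two
virial estimates with a logarithmic weight, the same kind of cut-off which
shows that a point in the plane has zero capacity. From \cite{AR10} we take
the formulation in Eddington-Finkelstein coordinates, the formula for the
radial acceleration, and the unweighted form of the identity behind
Lemma~\ref{lem:v1}. The counterpart of the bound $\int\dr b\,dr\leq1$ in
Schwarzschild coordinates is used in \cite{A07}.

\section{Spheres with an untrapped past}

Let $\mathcal Q$ be the quotient of the future of $\Sigma$ by the symmetry
group. We recall some standard facts, cf.~\cite[Sec.~3]{DR}. The manifold
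$\mathcal Q$ is two-dimensional, is bounded by $\Sigma$ and the center, and
has global null coordinates. By the Raychaudhuri equation, $r$ is a concave
function of the affine parameter along each radial light ray. Each point of
$\mathcal Q$ lies on exactly one ingoing ray which starts on $\Sigma$, and
along this ray the derivative of $r$ is negative. We label the ray which
starts at radius $r$ by the advanced time
\[
s=s_\Sigma(r):=\int_0^re^{2\lambda},
\]
and denote the inverse of $s_\Sigma$ by $r_\Sigma$; note that
$s_\Sigma(R)\leq D$. Then $(s,r)$ are coordinates on $\mathcal Q$, and
\[
g=-b^2h\,ds^2+2b\,ds\,dr+r^2d\omega^2,\qquad h:=1-\frac{2m}r,\quad b>0.
\]
Comparing with the metric of $\Sigma$ we see that $b=1$ there.

A particle is described by $r$, its canonical radial momentum $q=p_r>0$,
and the square $L$ of its angular momentum, which is conserved. We put
\[
\sigma:=1+\frac L{r^2},\qquad E:=\frac12\left(hq+\frac\sigma q\right).
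\]
A dot denotes the derivative along a trajectory with respect to proper time
$\tau$, and $r'$, $q'$ are the derivatives with respect to $s$. By
\cite[(1.2)--(1.10)]{AR10} the geodesic equations read
\begin{equation}\label{geo1}
\dot s=\frac qb,\qquad \dot r=\frac12\left(hq-\frac\sigma q\right),\qquad
r'=\frac b2\left(h-\frac\sigma{q^2}\right),
\end{equation}
\begin{equation}\label{geo2}
q'=-E\,\dr b+\frac{bq}r\,\dr m-\frac m{r^2}\,bq+\frac{bL}{r^3q},
\end{equation}
and with the abbreviation
\[
[\phi](s,r):=4\pi^2\int_0^\infty\!\!\int_0^\infty\phi\,f(s,r,q,L)\,dq\,dL
\]
the Einstein equations imply that
\begin{equation}\label{einstein}
\dr m=[E],\qquad \ds m=-[E\,r'],\qquad \dr b=\frac br\,[q].
\end{equation}
In particular,
\begin{equation}\label{bbound}
0<b\leq1,\qquad \dr b\geq0,\qquad \int\dr b\,dr\leq1
\ \mbox{ on each ingoing ray}.
\end{equation}
We also note the algebraic relations
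\begin{equation}\label{alg}
E+\dot r=hq,\qquad E-\dot r=\frac\sigma q,\qquad E^2=\dot r^2+h\sigma .
\end{equation}
On $\Sigma$ we have $E=e^{-\lambda}\vv$, $\dot r=e^{-\lambda}x\cdot v/|x|$,
and $L=|x\times v|^2$.

We label particles by their initial data and write $\sum$ for the integral
with respect to $e^\lambda\mathring f\,dx\,dv$; thus $\sum1=N$ and
$\sum L=N\ell^2$. Only particles with $L=0$ can hit the center. They form a
null set and are ignored. The Vlasov equation says that the flow transports
this measure, and that the number of particles crossing a curve in
$\mathcal Q$ is the integral of $[1]\,dr-[r']\,ds$. We use this in two ways.
Firstly, if each trajectory is followed while it is in a region
$\Omega\subset\mathcal Q$, then
\begin{equation}\label{fubini}
\sum\int\phi\,ds=\iint_\Omega[\phi]\,dr\,ds .
\end{equation}
Secondly, $dm=[E]\,dr-[E\,r']\,ds$, so the increment of $m$ along a curve is
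the sum of $E$ over the particles which cross it, with a sign given by the
direction of crossing.

\begin{lemma}\label{lem:basic}
\begin{itemize}
\item[(a)]
If $h>0$ at a point of $\mathcal Q$, then $0<h\leq1$ there and on the
outgoing ray which leads to this point.
\item[(b)]
Wherever $h>0$, the particles satisfy
\[
\frac\sigma q\leq2E,\quad q\leq\frac{2E}h,\quad
\max(r',\,q\,r')\leq\frac{bq}2,\quad b\,\dot s-\dot r\geq1,\quad
\ddot r\leq-\frac m{r^2}+\frac L{r^3}.
\]
\item[(c)]
If $h$ has a zero, then the development is future null geodesically
incomplete.
\end{itemize}
\end{lemma}

\prf
Along an outgoing ray $dr/ds=bh/2$. By the concavity of $r$, positivity of
$h$ propagates to the past. Hence $E>0$ and $dm/ds=[E(bh/2-r')]\geq0$ on
the ray. It starts at the center or on $\Sigma$, so $m\geq0$, which is (a).

The first two estimates in (b) follow from the definition of $E$. Next,
$r'\leq b/2$, and $r'>0$ implies $q>1$, which gives the third. Moreover,
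$b\dot s-\dot r\geq(q+1/q)/2\geq1$. If we differentiate $\dot r$ and insert
\eqref{geo1}--\eqref{einstein} we find, as in \cite[Lemma~4.2]{AR10}, that
\[
\ddot r=-\frac{m\sigma}{r^2}+\frac{hL}{r^3}
-\frac1r\left[\frac{(q\tilde E-E\tilde q)^2}{\tilde q}\right],
\]
where the tilde marks the variables of integration. This completes (b).

At a zero of $h$ we have $E>0$ and $r'<0$. If $f$ does not vanish
identically at this point, then $\ds h=2[E\,r']/r<0$. If it does, then
$\dr h=1/r$. In both cases $h<0$ at nearby points. So there are trapped
spheres, and (c) follows from Penrose's theorem \cite{Pen}, since $\Sigma$
is a non-compact Cauchy surface and the null energy condition holds.
\prfe

The heart of the matter is the following assertion.

\begin{theorem}\label{thm:ray}
Under the assumptions of Theorem~\ref{thm:main} the ingoing ray $s=S$ does
not contain a segment from $\Sigma$ to $r=r_1$, end points included, on
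which $h>0$.
\end{theorem}

Before we turn to its proof we deduce the main result from it.

\smallskip\noindent
{\bf Proof of Theorem~\ref{thm:main}.}
The ray $\gamma$ is the ray $s=S$. If $h$ has a zero on $\gamma$, then by
Theorem~\ref{thm:ray} the first zero has radius at least $r_1$, and
Lemma~\ref{lem:basic}~(c) gives incompleteness. A spherically symmetric,
asymptotically flat Einstein-Vlasov development with a trapped or marginally
trapped sphere has a complete future null infinity whose past has a
non-empty complement, cf.~\cite{Daf} and \cite[Sec.~12]{DR}. This is
case (a). If $h>0$ on all of $\gamma$, then $r>r_1$ on $\gamma$ by
Theorem~\ref{thm:ray}. Since $r$ is concave and strictly decreasing, the
affine length is finite. This is case (b).
\prfe

\section{Proof of Theorem~\ref{thm:ray}}

\subsection{The domain and the weight}

On $\Sigma$ we have $\sum E=M$. Hence Lemma~\ref{lem:basic}~(b) and the
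Cauchy-Schwarz inequality give, at the initial time,
\begin{equation}\label{init}
\sum q\leq2M\max e^{2\lambda}\leq D,\qquad
N^2\leq\sum q\,\sum\frac1q\leq2MD .
\end{equation}
In particular, $N\leq D$ and $r_1\leq M/80$. We put
$\Lambda:=2\cdot10^4K$, so that $S=\Lambda D$; note that $K\geq1$.

Assume that the theorem is false, and let $\Omega\subset\mathcal Q$ be the
causal past of the point $(S,r_1)$. It is compact by global hyperbolicity.
It is the union of the outgoing rays which end on the given segment, so
$0<h\leq1$ on $\Omega$ by Lemma~\ref{lem:basic}~(a). Let $\mathcal C$ be the
outgoing ray which ends at $(S,r_1)$. It starts at the center or on
$\Sigma$, and $r\leq r_1$ along it. By compactness, $f$, $1/b$, $q$, $1/q$,
and $L/r^2$ are bounded on the support of $f$ over $\Omega$. Thus
$[1]=O(r^2)$, and all the integrals over $\Omega$ below converge absolutely.

For $s\in[D,S]$ let $\Omega_s$ be the part of $\Omega$ with advanced time at
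most $s$. We define a curve $\Gamma_s$ from the center to the point of
$\Sigma$ with radius $r_\Sigma(s)\geq R$. If the ingoing ray $s$ reaches the
center within $\Omega$, then $\Gamma_s$ is this ray. Otherwise $\Gamma_s$
runs along $\Sigma$ to the initial point of $\mathcal C$ (this piece is
omitted if $\mathcal C$ starts at the center), then along $\mathcal C$ up to
advanced time $s$, and then outward along the ingoing ray $s$. Each particle
crosses $\Gamma_s$ exactly once, either initially or when it leaves
$\Omega_s$. We write $\sum_s$ for a sum in which every particle is evaluated
at this crossing. Along $\Gamma_s$ the radius increases strictly, and
\begin{equation}\label{masssum}
{\sum}_s E\,\mathbf 1_{\{r\leq\rho\}}=m|_{r=\rho}\leq\frac\rho2,\qquad
{\sum}_sE=M .
\end{equation}
The part of $\Gamma_s$ where $r>r_1$ lies on the ingoing ray $s$, and
$m\leq M$ there.

The following elementary fact is used twice. If a measure $\nu$ satisfies
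$\nu(]0,\rho])\leq\rho/2$ for all $\rho>0$ and $k\geq0$ is non-increasing,
then
\begin{equation}\label{layer}
\int k\,d\nu\leq\frac12\int_0^\infty k\,dr .
\end{equation}
It applies to $dm$ on $\Gamma_s$ and on every ingoing ray in $\Omega$.

Our weight is
\[
\chi(r):=\min\left\{1,\frac1\Lambda\ln\left(1+\sqrt{r/r_0}\right)\right\},
\qquad r_0:=\frac{r_1}{(e^\Lambda-1)^2}.
\]
It equals $1$ for $r\geq r_1$, and it is concave as a function of $\sqrt r$.
Therefore
\begin{equation}\label{chi}
0\leq r\,\dr\chi\leq\frac1{2\Lambda},\qquad
\sqrt{r/r_1}\leq\chi(r)\leq\frac1\Lambda\sqrt{r/r_0}\ \mbox{ for }r\leq r_1 .
\end{equation}
The two virial estimates produce the same two error terms. The first one is
due to the derivative of the weight, the second one to the centrifugal
force.

\begin{lemma}\label{lem:err}
We have
\[
I:=\iint_\Omega\dr\chi\,\frac b2\,[q]\,dr\,ds\leq\frac D4,\qquad
J:=\iint_\Omega\chi\left[\frac{bL}{r^3q}\right]dr\,ds\leq3\sqrt\kappa\,D .
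\]
\end{lemma}

\prf
By \eqref{einstein}, \eqref{bbound}, and \eqref{chi},
\[
I=\frac12\iint_\Omega r\,\dr\chi\,\dr b\,dr\,ds\leq\frac S{4\Lambda}
=\frac D4 .
\]
We split $J$ at $r=\kappa r_0$. Since $bL/(r^3q)\leq2E/r$, the inner part
contributes on each ingoing ray at most
\[
\int_{r\leq\kappa r_0}\frac{2\chi}r\,dm
\leq\frac1\Lambda\int_0^{\kappa r_0}\frac{dr}{\sqrt{r\,r_0}}
=\frac{2\sqrt\kappa}\Lambda
\]
by \eqref{layer} and \eqref{chi}, hence at most $2\sqrt\kappa D$ in total.
By Lemma~\ref{lem:basic}~(b), $d\tau\leq ds-dr$, so no particle spends more
than the proper time $S+R\leq2S$ in $\Omega$. By \eqref{fubini} and
$d\tau=(b/q)\,ds$ the outer part is at most $2SN\ell^2/(\kappa r_0)^3$. Now
\[
\frac{r_0^3}N\geq e^{-6\Lambda}\frac{r_1^3}N
\geq e^{-6\Lambda}\kappa^6M^2\left(\frac M{160D}\right)^3 .
\]
Hence the outer part is at most $\sqrt\kappa D$, provided that
\[
(M/\ell)^2\geq2\Lambda\,e^{6\Lambda}\,\kappa^{-19/2}(160D/M)^3 .
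\]
The logarithm of the right hand side is at most
$7\Lambda+10K+16\leq8\Lambda$, and $\ln(M/\ell)\geq5\Lambda$ by
\eqref{cold}.
\prfe

\subsection{Two virial estimates}

For $s\in[D,S]$ let $W_s$ be the set of particles which cross $\Gamma_s$
with $E<1$ and $r_1<r\leq8M/\kappa$. We define
\[
A(s):={\sum}_s\mathbf 1_{W_s}\,\frac bq\,\frac mr,\qquad
B(s):=\int_{r_1}^{r_\Sigma(s)}\frac mr\,\dr b\,dr
={\sum}_s\mathbf 1_{\{r>r_1\}}\,\frac{bq}r\,\frac mr .
\]

\begin{lemma}\label{lem:v1}
We have $\sum_s\chi q\leq5D$ for all $s\in[D,S]$, and
$\int_D^SB\,ds\leq5D$.
\end{lemma}

\prf
When \eqref{geo2} is integrated against $f$, the terms which are quadratic
in the matter cancel, because by \eqref{einstein},
\[
-[E]\,\dr b+\frac br\,[q]\,\dr m=-\dr m\,\dr b+\dr b\,\dr m=0 .
\]
We integrate the derivative of $\chi q$ along each trajectory from $\Sigma$
to $\Gamma_s$ and use \eqref{fubini}. This yields
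\[
{\sum}_s\chi q-\sum\chi q\Big|_\Sigma
=\iint_{\Omega_s}\left(\dr\chi\,[q\,r']-\chi\frac mr\,\dr b
+\chi\left[\frac{bL}{r^3q}\right]\right).
\]
Since $q\,r'\leq bq/2$, it follows from \eqref{init} and
Lemma~\ref{lem:err} that
\[
{\sum}_s\chi q+\iint_{\Omega_s}\chi\frac mr\,\dr b\leq D+I+J\leq5D .
\]
Both integrands on the left are non-negative, and $\chi=1$ for $r\geq r_1$.
\prfe

The second multiplier is adapted to the velocities of order $\sqrt\kappa$
which are typical for a weakly bound gas. It is responsible for the sharp
exponent.

\begin{lemma}\label{lem:v2}
We have $\int_D^SA\,ds\leq80\,MD/\sqrt\kappa$.
\end{lemma}

\prf
Let
\[
G(w):=\int_{-\infty}^w\frac{16M}{\kappa+4\xi^2}\,d\xi,\qquad
0<G<G_\infty:=\frac{8\pi M}{\sqrt\kappa},\qquad
0<G_w\leq\frac{16M}\kappa,
\]
where $G_w$ is the derivative of $G$. By Lemma~\ref{lem:basic}~(b),
\[
\frac d{ds}\bigl(\chi(r)\,G(\dot r)\bigr)
\leq G_\infty\,\dr\chi\,\frac{bq}2
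-\chi\,G_w(\dot r)\,\frac bq\,\frac m{r^2}
+\frac{16M}\kappa\,\chi\,\frac{bL}{r^3q}.
\]
For a particle in $W_s$ we have $\chi=1$, $\kappa\leq8M/r$, and by
\eqref{alg}, $\dot r^2<1-h\leq2M/r$. Thus $G_w(\dot r)\geq r$. We integrate
along the trajectories in $\Omega$ and sum over the particles to obtain
\[
\int_D^SA\,ds\leq G_\infty(N+I)+\frac{16M}\kappa J
\leq(10\pi+48)\frac{MD}{\sqrt\kappa},
\]
where we used $N\leq D$ and Lemma~\ref{lem:err}.
\prfe

\subsection{The effect of the binding energy}

We now show that a bound gas cannot make both $A$ and $B$ small.

\begin{lemma}\label{lem:slice}
For every $s\in[D,S]$,
\[
1\leq\frac{32}{\kappa M}\,A(s)+1536\,K\,B(s).
\]
\end{lemma}

\prf
First we check that few particles are close to the center. By
Lemma~\ref{lem:basic}~(b) and \eqref{masssum}--\eqref{chi},
\[
{\sum}_s\mathbf 1_{\{r\leq r_1\}}\frac1{\chi q}
\leq2\int_{r\leq r_1}\sqrt{r_1/r}\,dm\leq2r_1 .
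\]
The Cauchy-Schwarz inequality, Lemma~\ref{lem:v1}, and \eqref{r1S} give
\[
{\sum}_s\mathbf 1_{\{r\leq r_1\}}\leq\sqrt{10Dr_1}=\frac{\kappa N}4 .
\]
By \eqref{alg}, $E\geq\sqrt h\geq h$, so $1-E\leq2m/r<1$. Hence
\[
\kappa N={\sum}_s(1-E)\leq{\sum}_s\mathbf 1_{\{E<1\}}\frac{2m}r .
\]
The particles with $r\leq r_1$ contribute at most $\kappa N/4$ to the last
sum, and so do those with $r>8M/\kappa$. Therefore
\begin{equation}\label{potential}
{\sum}_s\mathbf 1_{W_s}\frac mr\geq\frac{\kappa N}4\geq\frac{\kappa M}4 .
\end{equation}

Assume first that $b(s,r_1)\geq1/2$, so that $b\geq1/2$ for $r\geq r_1$. A
particle in $W_s$ has $1/2<q<2/h$. If its radius is at least $4M$, then
$h\geq1/2$ and $b/q\geq1/8$. Otherwise $bq/r\geq1/(16M)$. So
\eqref{potential} implies $\kappa M/4\leq8A+16MB$. Since $1/\kappa\leq K$,
the assertion follows in this case.

Assume now that $b(s,r_1)<1/2$, that is,
$\int_{r_1}^{r_\Sigma(s)}\dr b\,dr>1/2$. Let
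\[
z:=\frac mr,\qquad \delta:=\frac1{32\,(1+\ln(32M/r_1))} .
\]
The set where $z\geq\delta$ contributes at most $B/\delta$ to this integral.
Where $z<\delta$ we have $h\geq1/2$ and $q\leq4E$, so by \eqref{einstein},
$\dr b\leq4\,\dr m/r=4(\dr z+z/r)$. The integral of $\dr z$ over this set is
the increment of $\min(z,\delta)$. Hence the set contributes at most
\[
4\delta+4\int_{r_1}^\infty\min\left(\delta,\frac Mr\right)\frac{dr}r
\leq4\delta\left(1+\ln\frac{32M}{r_1}\right)+\frac18=\frac14 .
\]
We conclude that $1\leq4B/\delta$. Finally,
$32M/r_1\leq5120D/(\kappa^2M)$, so that
\[
1+\ln\frac{32M}{r_1}\leq10+2\ln\frac1\kappa+\ln\frac DM\leq12K
\]
and $4/\delta\leq1536K$.
\prfe

We integrate the inequality in Lemma~\ref{lem:slice} over $[D,S]$ and apply
Lemmas~\ref{lem:v1} and~\ref{lem:v2}. After division by $D$,
\[
\Lambda-1\leq2560\,\kappa^{-3/2}+7680\,K\leq10240\,K .
\]
This contradicts $\Lambda=2\cdot10^4K$ and proves Theorem~\ref{thm:ray}.
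\prfe

\section{Proof of Theorem~\ref{thm:sharp}}

We construct weakly bound steady states whose particles move on nearly
radial orbits. A static metric has the form
$-e^{2\mu}dt^2+e^{2\lambda}dr^2+r^2d\omega^2$ with
$e^{-2\lambda}=h=1-2m/r$. Any function of $e^\mu\vv$ and $L=|x\times v|^2$
solves the Vlasov equation. With such an ansatz and $y=\mathrm{const}-\mu$
the Einstein-Vlasov system reduces to
\begin{equation}\label{ode}
\frac{dm}{dr}=4\pi r^2\rho,\qquad
-r\frac{dy}{dr}=\frac1h\left(\frac mr+4\pi r^2p\right),
\end{equation}
where $\rho=\int\vv f\,dv$, $p=\int w^2\vv^{-1}f\,dv$, and $w=x\cdot v/r$,
cf.~\cite{RaRe,Rein94}. We fix non-trivial, non-negative functions
$\phi,\psi\in C_c^\infty(]0,1[)$ and put
\[
f=\phi\left(\frac{1-e^{-y}\vv}\eta\right)\psi(L),\qquad
m(0)=0,\quad y(0)=y_0:=\frac1{20}.
\]
The parameter $\eta>0$ is small, and positive constants $c$, $C$ do not
depend on it.

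\subsection{Estimates for the source terms}

The functions $\rho$ and $p$ depend smoothly on $r>0$ and $y$, and they
vanish for $y\leq0$. Let $0<y\leq y_0$. On the support of $f$ we have
$\vv<e^y$ and hence $|v|^2\leq3y$. Thus $p\leq3y\rho$, and $f=0$ for
$r\leq r_a:=(\min\supp\psi)^{1/2}$. We claim that
\begin{equation}\label{upper}
r^2\rho\leq C\min\left(\sqrt\eta,\frac\eta{\sqrt y}\right),
\end{equation}
\begin{equation}\label{lower}
r^2\rho\geq\frac{c\,\eta}{\sqrt y}\quad
\mbox{if }y\geq4\eta\mbox{ and }r^2y\geq1 .
\end{equation}
Recall that $dv=\pi r^{-2}dw\,dL$. If $y\leq4\eta$, then
$r^2\rho\leq C\sqrt y$, which implies \eqref{upper}. If $y\geq4\eta$ we use
$\xi=\vv$ in place of $w$:
\[
r^2\rho=2\pi\iint_{L<r^2(\xi^2-1)}
\phi\left(\frac{1-e^{-y}\xi}\eta\right)
\frac{\xi^2\,\psi(L)}{\sqrt{\xi^2-1-L/r^2}}\,dL\,d\xi .
\]
Here $\xi$ ranges over an interval of length $e^y\eta$ on which
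$y\leq\xi^2-1\leq3y$. This gives \eqref{lower}. It also gives
\eqref{upper}, since for $u>0$,
\[
\int_0^{\min(1,r^2u^2)}\frac{dL}{\sqrt{u^2-L/r^2}}\leq\frac2u .
\]

The solution of \eqref{ode} is constant on $[0,r_a]$, and $y$ is
non-increasing. By \eqref{upper}, $m/r\leq C\sqrt\eta$, so the solution
exists for all $r$. As long as $y>0$, \eqref{upper} and the monotonicity of
$y$ also give $m/r\leq C\eta/\sqrt y$ and hence
$-r\,dy/dr\leq C\eta/\sqrt y$. Thus
$y^{3/2}\geq y_0^{3/2}-C\eta\ln(r/r_a)$ for $r\geq r_a$, and
\begin{equation}\label{long}
y(r)\geq y_0/2\quad\mbox{for }r\leq e^{c/\eta}.
\end{equation}

\subsection{The radius and the binding energy}

Let $y_*:=\theta\eta^{2/3}$, where $\theta>0$ is fixed below independently
of $\eta$. For small $\eta$ we have $4\eta\leq y_*<y_0/2$. The function $y$
takes the value $y_*$ at some radius $r_2$. Otherwise \eqref{lower} would
give $m/r\geq c\eta$ for large $r$ and hence $y\to-\infty$. By \eqref{long},
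$r_2\geq e^{c/\eta}$.

We claim that $m/r\geq2y$ at some radius $r_3\leq r_2$. If not, then
$-r\,dy/dr\leq4y$ on $]0,r_2]$, since $4\pi r^2p\leq C\sqrt\eta\,y$ and $h$
is close to $1$. So $y\leq16y_*$ on $[r_2/2,r_2]$, and \eqref{lower} applies
on this interval. It yields
\[
\frac{m(r_2)}{r_2}\geq\frac{c_1\eta}{\sqrt{y_*}}=c_1\theta^{-3/2}y_*
\]
with $c_1$ independent of $\theta$. This is a contradiction if we fix
$\theta$ so that $c_1\theta^{-3/2}\geq2$.

For $r\geq r_3$ we have $dy/dr\leq-m(r_3)/r^2$, and thus $y(2r_3)\leq0$.
Hence $y$ has a zero $R\leq2r_3$, beyond which there is vacuum, and
\begin{equation}\label{MR}
\frac MR\geq\frac{m(r_3)}{2r_3}\geq\theta\eta^{2/3},\qquad R\geq e^{c/\eta}.
\end{equation}
With $\mu:=y(\infty)-y$ we obtain a smooth, asymptotically flat, static
solution with admissible data. It is causally geodesically complete, because
$\mu$ and $\lambda$ are bounded and $e^{2\mu}\dot t$ is constant along
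geodesics.

It remains to estimate $\kappa$. Let $p_T$ be the tangential pressure, so
that $p+2p_T=\int|v|^2\vv^{-1}f\,dv$. The Vlasov equation implies the
Tolman-Oppenheimer-Volkoff equation, which can be written as
\[
\frac d{dr}(r^3p)=r^2(p+2p_T)+r^3\frac{dy}{dr}(\rho+p).
\]
Integration gives
\[
\int(p+2p_T)\,dx
=\int\frac1h\left(\frac mr+4\pi r^2p\right)(\rho+p)\,dx .
\]
Since $r^2(\rho+p)\leq C\sqrt\eta$, the term with the factor $4\pi r^2p$ can
be absorbed on the left. With $U:=\int(m/r)\rho\,dx\geq M^2/(2R)$ we find
\[
\iint|v|^2f\,dv\,dx\leq e^{y_0}(1+3y_0)(1+C\sqrt\eta)\,U\leq\frac54\,U .
\]
Therefore
\[
N-M\geq\iint\left(\frac mr-\frac{|v|^2}2\right)f\,dv\,dx
\geq\left(e^{-y_0}-\frac58\right)U\geq\frac{M^2}{8R}.
\]
Moreover, $N\leq2M$, $D\leq2R$, and $\ell\leq1$. Together with \eqref{MR}
this shows that
\[
\kappa\geq c\,\eta^{2/3},\qquad \frac DM\leq C\eta^{-2/3},\qquad
\ln\frac M\ell\geq\frac c\eta\geq c\,\kappa^{-3/2}.
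\]
Since the solution is complete, \eqref{cold} must fail. Hence
$c/\eta\leq\kappa^{-3/2}+\ln(C\eta^{-2/3})$, and $\kappa\leq C\eta^{2/3}$
for small $\eta$. So $\kappa\to0$ as $\eta\to0$, and $D/M\leq C/\kappa$.
\prfe

\section{Proof of Theorem~\ref{thm:in} and of the corollaries}

\subsection{Proof of Theorem~\ref{thm:in}}

Assume that the development is future causally geodesically complete. By
Lemma~\ref{lem:basic}, $0<h\leq1$ on $\mathcal Q$. Every ingoing ray reaches
the center, so $\mathcal Q=\{r\geq0,\ s\geq s_\Sigma(r)\}$. In this section
we put
\[
r_0:=\frac{2\ell_0}{w_0},\qquad \alpha:=1+\frac1{w_0^2}.
\]
By assumption, $r_0<P\leq M<R$.

Consider a particle in $Z_0:=Z\cap\{|x|\geq r_0\}$. By
Lemma~\ref{lem:basic}~(b), $\dot r^2+L/r^2$ is non-decreasing while
$\dot r<0$. Since $L/r^2\leq w_0^2/4$ for $r\geq r_0$, the particle keeps
moving inward with
\begin{equation}\label{speed}
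E\geq|\dot r|\geq\frac{\sqrt3}2\,|\dot r(0)|\geq\frac{\sqrt3}2\,w_0
\end{equation}
until it reaches $r_0$, which by completeness it does. On the way,
\eqref{geo1} and \eqref{alg} give
\begin{equation}\label{lag}
b\left|\frac{ds}{dr}\right|=\frac q{|\dot r|}
=\frac\sigma{|\dot r|(E+|\dot r|)}\leq\frac\sigma{2\dot r^2}\leq\alpha .
\end{equation}
For $\zeta\in Z_0$ and $r\in[r_0,R]$ let $s_\zeta(r)$ be the advanced time
at which this particle first has radius at most $r$. It is continuous in
$(\zeta,r)$. The pieces of trajectories in question fill a compact set, on
which $b$ is bounded from below, so the functions $s_\zeta$ are uniformly
Lipschitz continuous. Hence
\[
T(r):=\max\Bigl\{s_\Sigma(R),\ \max_{\zeta\in Z_0}s_\zeta(r)\Bigr\}
\]
is Lipschitz continuous, with $T(R)=s_\Sigma(R)$. At a point of
differentiability either $T$ has its minimal value $s_\Sigma(R)$ and
derivative zero, or it touches one of the functions $s_\zeta$ from above at
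a radius less than the initial radius of $\zeta$. By \eqref{lag},
$b(T(r),r)\,dT/dr\geq-\alpha$ almost everywhere.

We now consider
\[
\Theta(r):=\int_{s_\Sigma(r)}^{T(r)}b(s,r)\,ds,\qquad
F_\pm(r):=\int_{s_\Sigma(r)}^{T(r)}[E\max(\pm r',0)](s,r)\,ds .
\]
The functions $F_+$ and $F_-$ are the sums of $E$ over the outward and the
inward crossings of the sphere of radius $r$ up to the time $T(r)$. By
\eqref{alg}, $E\,r'=bE\dot r/q\leq b(E+\dot r)^2/(4q)\leq bq/4$. Hence
\eqref{einstein} gives
\[
\frac{d\Theta}{dr}\geq-\alpha-\frac{ds_\Sigma}{dr}+\frac4r\,F_+(r).
\]
Since $\Theta(R)=0$ and $\Theta(r_0)\geq0$, it follows that
\begin{equation}\label{fluxbound}
4\int_{r_0}^RF_+(r)\,\frac{dr}r\leq\alpha R+s_\Sigma(R)\leq(\alpha+1)D .
\end{equation}
On the other hand, each particle of $Z$ which starts outside the radius
$r\geq r_0$ has crossed it inward by the time $T(r)$. The sum of
$|\dot r(0)|$ over $Z$ is $P$, and the particles which start inside $r$
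contribute at most $\mathring m(r)$ to it. By \eqref{speed},
$F_-(r)\geq\frac{\sqrt3}2(P-\mathring m(r))$. This energy cannot remain
inside the sphere: for $r_0\leq r\leq P$,
\[
F_+(r)=F_-(r)+\mathring m(r)-m(T(r),r)
\geq\frac{\sqrt3}2P-\frac r2\geq\frac P4 .
\]
Now \eqref{fluxbound} yields $P\ln(P/r_0)\leq(\alpha+1)D$, contrary to the
assumption.
\prfe

\subsection{Proof of Corollaries~\ref{cor:dust} and~\ref{cor:small}}

For $\mathring f$ as in Corollary~\ref{cor:dust} the energy density differs
from that of the dust by at most $\epsilon n$. Hence $\lambda$, $M$, $N$,
and $D$ converge to their dust values as $\epsilon\to0$, uniformly in $r$
and in the choice of $\mathring f$. Moreover, $|x\times v|\leq R\epsilon$ on
the support. If the dust satisfies $M<N$, then $K$ stays bounded, and
Theorem~\ref{thm:main} applies for small $\epsilon$. For $u=0$ this is the
case, because
\[
N-M=\int(e^\lambda-1)\,d\mathring m\geq\int\frac{\mathring m}r\,d\mathring m
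\geq\frac{M^2}{2R}.
\]
In the other case we choose a closed annulus on which $n>0$ and
$x\cdot u<0$, and let $Z$ be the part of $\supp\mathring f$ over it. Then
$w_0$ and $P$ are bounded away from zero for small $\epsilon$, while
$\ell_0=R\epsilon\to0$. So Theorem~\ref{thm:in} applies.

To prove Corollary~\ref{cor:small} we fix a non-trivial, non-negative
function $H\in C_c^\infty(]1,2[^3)$. For $\epsilon,\delta\in]0,1]$ and
$\beta\geq1$ let
\[
\mathring f(x,v):=\frac\epsilon{\delta^2\beta^4}\,
H\left(|x|,-\frac{x\cdot v}{\beta|x|},
\frac{|x\times v|^2}{\delta^2\beta^2}\right).
\]
Its energy density is
\[
\frac{\pi\epsilon}{r^2}\iint
\sqrt{\beta^{-2}+\xi^2+\delta^2\zeta/r^2}\;H(r,\xi,\zeta)\,d\xi\,d\zeta ,
\]
which is $O(\epsilon)$ in $C^k$, uniformly in $\delta$ and $\beta$. The same
substitution shows this for the current and the pressures. The metric of
$\Sigma$ is determined by $\mathring m$, and the only non-trivial component
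of the second fundamental form is the current multiplied by
$4\pi re^{3\lambda}$. We fix $\epsilon$ so small that these quantities obey
the asserted bounds and $e^{2\lambda}\leq2$. In Theorem~\ref{thm:in} we can
take
\[
Z=\supp\mathring f,\quad w_0=\beta/2,\quad \ell_0=2\delta\beta,\quad D\leq4,
\]
and $P$ is a fixed positive multiple of $\epsilon$. The assumption of that
theorem holds if $\ln(P/(8\delta))>24/P$. We fix $\delta$ accordingly,
independently of $\beta$. Now $\mathring f$ is $\beta^{-4}$ times a fixed
test function of $(x,v/\beta)$, and $|v|$ is of order $\beta$ on its
support. Hence $\|\vv^a\mathring f\|_{C^k}\leq C\beta^{a-4}$, and it remains
to choose $\beta$ large.
\prfe

\end{document}
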